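\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{\bf Theorem}
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem*{conjecture}{\bf Conjecture}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\G{{\mathbb G}}
\def\Qab{\Q^{\rm ab}}
\def\cO{{\mathcal O}}
\def\cR{{\mathcal R}}
\def\cF{{\mathcal F}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cU{{\mathcal U}}
\def\bnu{{\boldsymbol\nu}}
\def\bmu{{\boldsymbol\mu}}
\def\sA{{\mathsf A}}
\def\Tr{{\rm Tr}}
\def\rank{\operatorname{rank}}
\def\dlog{{\rm d}\log}

\begin{document}

\title[Unicritical polynomials of large degree]{Galois conjugacy of postcritically finite unicritical polynomials of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

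\begin{abstract}
We prove that Milnor's irreducibility conjecture for unicritical polynomials with a preperiodic critical point holds, for any given preperiod and period, as soon as the degree $D$ is large enough. We also show that the Gleason polynomial of any given period $n\geq 4$ is irreducible for all large $D$, with alternating or symmetric Galois group. No arithmetic condition is imposed on $D$. The proof rests on the action of complex conjugation.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Fix $D\geq 2$. Up to affine conjugacy, the unicritical polynomials of degree $D$ are $z^D$ and the maps
\[f_a(z)=az^D+1,\quad a\in\C\smallsetminus\{0\}.\]
Set $P_j(a):=f_a^{\circ j}(0)$. The critical orbit of $f_a$ can be finite in two ways.
\begin{itemize}
\item The point $0$ is periodic, of exact period $n\geq 2$. These parameters are the roots of the \emph{Gleason polynomial} $R_n\in\Z[a]$.
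\item The point $0$ has exact preperiod $k\geq 2$ and exact period $n\geq 1$. Then $P_{k+n-1}(a)=\omega P_{k-1}(a)$ for a root of unity $\omega$ whose order $d\geq 2$ divides $D$. The parameters with given $k$, $n$ and $d$ are the roots of the \emph{Misiurewicz polynomial} $R_{k,n,d}\in \Z[a]$.
\end{itemize}
These polynomials are monic with simple roots; the notation is that of \cite{BEK}. Milnor \cite{milnor} asked how such parameters split into Galois conjugacy classes. The expected answer in the second case is the following (see \cite{BEK} and \cite[Conjecture 1.1]{BG}).

\begin{conjecture}
Every polynomial $R_{k,n,d}$ is irreducible over $\Q$.
\end{conjecture}

Goksel \cite{goksel} proved this for $n=1$ and $D$ prime, and for $n=D=2$. Buff, Epstein and Koch \cite{BEK} proved it for $n\leq 2$ when $D$ is a prime power, for $n=3$ when $D\in\{2,8\}$, and for a few small values of $(k,n,d)$ in general degree; see also \cite{goksel2,BG}. The general results among these come from ramification at the prime dividing $D$, and they are limited to small periods.

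Gleason polynomials are unramified at the primes dividing $D$, and much less is known about them \cite[Question 1.2]{BG}. Buff \cite{buff} showed that $R_3$ is irreducible unless $D\equiv 1\pmod 6$, in which case it is the product of $a^2+a+1$ and an irreducible polynomial. For $n\geq 4$, we know of no irreducibility result beyond computations. In a related direction, Sano \cite{sano} recently determined the postcritically finite parameters which lie in the maximal abelian extension $\Qab$ of $\Q$.

In this article, we answer both questions for every period and preperiod, provided the degree is large.

\begin{theorem}\label{theo:gleason}
For each $n\geq 4$, there is $D_0$ such that for all $D\geq D_0$, the polynomial $R_n$ is irreducible over $\Q$. Moreover, its Galois group is the alternating or the symmetric group on its roots.
\end{theorem}

\begin{theorem}\label{theo:mis}
For each $k\geq 2$ and $n\geq 1$, there is $D_0$ such that for all $D\geq D_0$ and all $d\geq 2$ dividing $D$, the polynomial $R_{k,n,d}$ is irreducible over $\Q$. Moreover, its roots with a given $\omega$ are conjugate over $\Qab$.
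\end{theorem}

Together with Buff's result, this yields the following classification.

\begin{corollary}
Fix a bound on the size of the critical orbit. For $D$ large enough, two parameters whose critical orbits obey this bound are Galois conjugate if and only if they have the same preperiod, the same period and, in the strictly preperiodic case, the same $d$. The only exception is that for $D\equiv 1\pmod 6$, the roots of $a^2+a+1$ form a separate class in period $3$.
\end{corollary}

Our proof gives no explicit value of $D_0$. It says nothing about a fixed degree such as $D=2$. The classification of finite simple groups is used only for the second assertion of Theorem \ref{theo:gleason}.

In \S\ref{sec:orbit}, we view the critical orbit as a solution $\xi$ of a system $x_i^D=L_i(x)$ in $r$ variables. The conjugates of $\xi$ are close to the unit torus, where complex conjugation is close to inversion. For $r=1$, this is the situation of Selmer's theorem on trinomials \cite{selmer}: the trace of $\xi-1/\xi$ is an integer of bounded size, and can be computed. That idea, developed in \cite{ljunggren,schinzel,smyth}, is our starting point. For $r\geq 2$, the traces are too large to be determined by estimates. Lehmer-type bounds in higher dimension \cite{AD} lose a power of $\log D$, so they do not suffice either.

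We instead regard the trace as an element of a module over a ring of differential operators (\S\ref{sec:trace}). In \S\ref{sec:rigid}, we show that integrality and complex conjugation force it to be a constant multiple of an explicit form. The tools are the product formula for determinants, a monodromy argument, and a commutator argument modeled on the use of Wronskians in transcendence theory. In \S\ref{sec:irred}, we show that the constant is large enough for the Galois orbit to contain more than half of the solutions. This last step requires the coordinates of $\xi$ to have no small multiplicative relation, which we check in \S\ref{sec:mult}.

\section{The critical orbit}\label{sec:orbit}

\subsection{A system of equations}\label{sec:system}

Let $a$ be a root of $R_n$ with $n\geq 4$, or a root of $R_{k,n,d}$. Set $u_j:=P_j(a)$. In the first case, set $\ell:=n$, $\omega:=0$ and $u_*:=1$. In the second case, set $\ell:=k+n-1$ and $u_*:=u_{k-1}$. Then $u_1=1,u_2,\ldots,u_\ell$ are distinct, only $u_\ell$ may vanish, and
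\[a=u_2-1,\qquad u_\ell=\omega u_*,\qquad u_j^D=\frac{u_{j+1}-1}{u_2-1}\quad (1\leq j<\ell).\]
Set $r:=\ell-2$. If $r=0$, then $a=\omega-1$ and Theorem \ref{theo:mis} is clear. So we assume $r\geq 1$. The polynomial $P_j$ is monic of degree $(D^{j-1}-1)/(D-1)$. Thus $a$ is an algebraic integer, and for a given $\omega$ there are at most $(1+o(1))D^r$ such parameters.

The point $\xi:=(u_2,\ldots,u_{\ell-1})$ of the torus $\G:=\G_m^r$ solves the system
\begin{equation}\label{eq:system}
x_i^D=L_i(x),\qquad L_i(x):=(\omega x_*-1)^{b_i}\prod_{j=1}^r(x_j-1)^{b_{ij}}\qquad (1\leq i\leq r),
\end{equation}
where $L_i=(x_{i+1}-1)/(x_1-1)$ for $i<r$ and $L_r=(\omega x_*-1)/(x_1-1)$.

We shall study all systems \eqref{eq:system} of the following kind. The $b_i$ are integers and $B:=(b_{ij})\in{\rm GL}_r(\Z)$. Either $x_*$ is one of the coordinates, in which case the system is \emph{mixed}, or $x_*=1$. The number $\omega\neq1$ is a root of unity, or is $0$ when $x_*=1$. At a solution, we require that none of the factors $x_j-1$ and $\omega x_*-1$ vanish. A $q$-tuple of roots of $R_n$ also gives a solution of such a system, with $\omega=0$, $x_*=1$ and $B$ block diagonal.

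\subsection{The size of the orbit}

\begin{lemma}\label{lem:size}
There is a constant $C$, depending only on $\ell$, such that for every complex embedding $\sigma$, every finite valuation $v$ and every $j$,
\begin{equation}\label{eq:size}
\bigl|\log|\sigma(\xi_j)|\bigr|\leq \frac{C\log D}{D}\quad\text{and}\quad 0\leq v(\xi_j)\leq \frac{v(D)}{D-1}.
\end{equation}
\end{lemma}

\begin{proof}
The conjugates of $a$ are parameters of the same type, so we may ignore $\sigma$. Choose $c$ with $c^{D-1}=a$. The critical orbit of $g(z):=z^D+c$ is $z_j=cu_j$. Since it is bounded, $|z_j|^{D-1}\leq 2$. Hence $|g'|<6D$ within distance $2^{1/(D-1)}/D$ of this orbit.

Suppose $0<|z_j|^{D-1}<(6D)^{-j}$. Then $g^{\circ j}$ maps the disk $|z|\leq(1+1/D)|z_j|$ into the disk centered at $z_j$ of radius ${\rm e}\,(6D)^{j-1}|z_j|^D<|z_j|/D$. So $g^{\circ j}$ has an attracting fixed point which attracts $0$. Attracting cycles of $g$ contain $0$, because the critical orbit is finite. This forces $z_j=0$, a contradiction. Since $u_j=z_j/z_1$, the first estimate follows.

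For the second one (compare \cite{goksel,BG}), let $m\geq 1$ be least with $v(u_m)>0$; if there is no such $m$, we are done. We have $u_{m+i}\equiv u_i\pmod{u_m^D}$ for $i\geq1$. So $v(u_i)=v(u_m)$ if $m\mid i$ and $v(u_i)=0$ otherwise. It follows that $m\mid n$. In the periodic case, $u_m=0$ and $m=n$. In the other case, $au_n^D=u_{n+1}-u_1$ divides $u_\ell-u_{k-1}=(\omega-1)u_{k-1}$, and $\omega-1$ divides $D$. Thus $Dv(u_m)\leq v(D)+v(u_m)$.
\end{proof}

\subsection{A lower bound for the degree}\label{sec:conv}

From now on, $r$, $B$, $(b_i)$ and $x_*$ are fixed. The degree $D$ runs through an infinite set equipped with a nonprincipal ultrafilter. All other objects may depend on $D$. Equalities, inequalities and limits are understood along the ultrafilter. The letters $C$ and $c$ denote positive constants independent of $D$.

A quantity is $D^{o(1)}$ if it is at most $D^\eta$ for every fixed $\eta>0$. It is \emph{moderate} if its modulus is at most $\exp(D^{o(1)})$, and \emph{negligible} if its modulus is at most $\exp(-D^c)$ for some $c$. Thus a number is either negligible or has a moderate inverse. We shall also use the \emph{diagonal argument}: if an object can be found with bounds $D^\eta$ for every fixed $\eta>0$, then one can be found with bounds $D^{o(1)}$.

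For $m\in\Z^r$, set $|m|:=\max|m_i|$. The degree of a Laurent polynomial is the largest $|m|$ among its monomials $x^m$. We say that $\xi$ is \emph{generic} if $\xi^m$ is not a root of unity for any $m\neq 0$ with $|m|=D^{o(1)}$.

\begin{proposition}\label{prop:degree}
Let $\xi$ be a generic solution of \eqref{eq:system} satisfying \eqref{eq:size}, and let $K$ be an abelian number field containing $\omega$. Then
\[[K(\xi):K]\geq \bigl(1/\sqrt3-o(1)\bigr)D^r.\]
If the system is not mixed, then $[K(\xi):K]\geq(1-o(1))D^r$.
\end{proposition}

The proof occupies \S\ref{sec:trace}, \S\ref{sec:rigid} and \S\ref{sec:degree}.

\section{Multiplicative relations}\label{sec:mult}

In this section, $\xi$ is a solution of \eqref{eq:system} satisfying \eqref{eq:size}.

\subsection{Traces of monomials}

We use the theorem of Amoroso and Zannier \cite{AZ}: there is an absolute constant $c>0$ such that, if $K$ is an abelian number field, $\beta\neq0$ is algebraic but not a root of unity, and $N=[K(\beta):K]$, then the Weil height of $\beta$ satisfies
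\[h(\beta)\geq \frac cN\left(\frac{\log\log 5N}{\log 2N}\right)^{13}.\]
We combine it with a discriminant estimate of the kind used in equidistribution \cite{bilu}.

\begin{lemma}\label{lem:traces}
Let $S$ be a set of exponents of size $D^{o(1)}$ such that $\xi^{m-m'}$ is not a root of unity for $m\neq m'$ in $S$. For any abelian number field $K$, the matrix $\bigl(\Tr_{K(\xi)/K}\,\xi^{m-m'}\bigr)_{m,m'\in S}$ is invertible. In particular, the $\xi^m$, $m\in S$, are linearly independent over $\Qab$.
\end{lemma}

\begin{proof}
Let $\beta=\xi^{m-m'}$ with $m\neq m'$. By \eqref{eq:size}, $h(\beta)\leq D^{-1+o(1)}$, so that $N:=[K(\beta):K]\geq D^{1/2}$. Given an embedding of $K$, let $\beta_1,\ldots,\beta_N$ be the corresponding conjugates of $\beta$. Set $\zeta_i:=\beta_i/|\beta_i|$ and $\rho:=1-D^{-1/3}$. Since $|\beta_i-\zeta_i|\leq D^{-2/3}$,
\[|\beta_i-\beta_j|\leq\bigl(1+O(D^{-1/3})\bigr)\,|1-\rho\zeta_i\bar\zeta_j|.\]
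In addition, $\sum_{i,j}\log|1-\rho\zeta_i\bar\zeta_j|=-\sum_{l\geq1}\rho^l\bigl|\sum_i\zeta_i^l\bigr|^2/l$. Therefore
\[\sum_{i\neq j}\log|\beta_i-\beta_j|\leq-\rho\Bigl|\sum_i\zeta_i\Bigr|^2+O(N^2D^{-1/3}).\]
By the product formula and \eqref{eq:size}, the mean of the left side over the embeddings of $K$ is at least $-N^2D^{-1+o(1)}$. So the mean of $|\sum\beta_i/N|^2$ is $O(D^{-1/3})$. Since $S$ has $D^{o(1)}$ elements, our matrix divided by $[K(\xi):K]$ is within $o(1)$ of the identity, in operator norm, in some embedding.
\end{proof}

\subsection{Torsion cosets}

A torsion coset is a translate of a subtorus by a point of finite order. We call a torsion coset $T\ni\xi$ \emph{special} if $T\neq\G$ and, for every $m\in\Z^r$ such that $x^m$ is constant on $T$, the function $L^m:=\prod L_i^{m_i}$ is also constant on $T$.

\begin{lemma}\label{lem:coset}
If $\xi$ is not generic, it lies in a special coset.
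\end{lemma}

\begin{proof}
Choose a maximal linearly independent family of exponents $m$ of size $D^{o(1)}$ with $\xi^m$ a root of unity. Let $\Lambda\neq0$ be the intersection of its $\Q$-span with $\Z^r$, and let $T$ be the torsion coset defined by $x^m=\xi^m$, $m\in\Lambda$.

Let $F$ be a Laurent polynomial over $\Qab$, of degree $D^{o(1)}$, which vanishes at $\xi$. On $T$, two monomials whose exponents are congruent modulo $\Lambda$ differ by a root of unity. Collect such monomials. By maximality, Lemma \ref{lem:traces} applies to the remaining exponents, so $F$ vanishes on $T$. Applying this to the numerator of $L^m-\xi^{Dm}$, for $m$ in our family, shows that $T$ is special.
\end{proof}

\subsection{The case of a critical orbit}

Let $u$ be a nonconstant multiple of a character on a torsion coset $T$. Its \emph{direction} is the line spanned by that character. The divisor of $u-1$ is reduced and nonempty, and two such divisors have no common component when the directions differ. If $u'$ is another multiple of a character and $(u-1)/(u'-1)$ is constant, then comparing constant terms gives $u=u'$.

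\begin{lemma}\label{lem:generic}
The point $\xi=(u_2,\ldots,u_{\ell-1})$ of \S\ref{sec:system} lies in no special coset. The same holds for the point defined by $q$ distinct roots of $R_n$, $n\geq4$. Consequently, these points are generic.
\end{lemma}

\begin{proof}
Suppose $T$ is special, of dimension $t$. Consider first a single parameter. View $u_1,\ldots,u_\ell$ as functions on $T$, with $u_1=1$ and $u_\ell=\omega u_*$. They are pairwise distinct. If $\sum_{j=2}^\ell m_j=0$ and $\prod u_{j-1}^{m_j}$ is constant on $T$, then $\prod(u_j-1)^{m_j}$ is constant too. Let $Y\subset\R^{\{2,\ldots,\ell\}}$ be the orthogonal of these vectors $m$. It has dimension $t+1$ and contains ${\bf 1}=(1,\ldots,1)$.

\medskip
\noindent{\bf Case 1: $u_i/u_{i'}$ is constant for some $1\leq i<i'<\ell$.}
Then $(u_{i+1}-1)/(u_{i'+1}-1)$ is constant, so $u_{i+1}$ and $u_{i'+1}$ are constant. Applying this to the pair $(1,i+1)$, and then to $(1,2)$, $(1,3)$, and so on, we see that $T$ is a point. So $u_2,\ldots,u_{\ell-1}$ are roots of unity, and $|u_j-1|=|u_2-1|$ for $2\leq j\leq\ell$. At most two points of the unit circle are at a given distance from $1$.

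In the periodic case, this forces $n=4$ and $u_2=1/u_3=\zeta$, a primitive sixth root of unity. Then $a=\zeta^2$. The equation $u_3=a\zeta^D+1$ gives $D\equiv2\pmod 6$, whereas $a\zeta^{-D}+1=0$ gives $D\equiv5\pmod6$.

In the preperiodic case, it forces $\ell=3$ and $u_3=1/u_2$, so that $u_2^D=-1/u_2$. Since $u_3^D$ equals $1$ or $u_2^D$, we have $u_2^{2D}=1$. Hence $u_2^2=1$ and $u_3=u_2$. Both conclusions are absurd.

\medskip
\noindent{\bf Case 2: no such quotient is constant.}
Then no two coordinates agree identically on $Y$. Group the indices $j$ with $u_j$ nonconstant into classes $G$, according to direction. There are at least $t$ classes. For a prime divisor $Z$ of $T$, the vector $({\rm ord}_Z(u_j-1))_j$ belongs to $Y$, has entries $0$ or $1$, and is supported in one class. Let $Y_G\neq0$ be the span of those supported in $G$.

If $u_\ell$ is constant, then ${\bf 1}\notin\bigoplus Y_G$. If not, the divisors of $u_*-1$ and $\omega u_*-1$ are disjoint, so $\dim Y_G\geq2$ for the class of $\ell$. As $\dim Y=t+1$, there are exactly $t$ classes. Moreover, $Y$ is the direct sum of the $Y_G$, together with $\R{\bf 1}$ in the first situation. Each $Y_G$ is a line, except for one plane in the second situation.

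A line $Y_G$ is spanned by the indicator of $G$, so $G$ has one element. The plane is spanned by the indicator of its class and a vector with entries $0$ or $1$, so that class has two elements. In both situations there are $\ell-2$ classes. Thus $t=r$, a contradiction.

\medskip
Now consider $q$ distinct roots of $R_n$. By the above, $T$ projects onto each of the $q$ factors. Since $B$ is unimodular, the functions $x_j-1$ and the functions $L_j$ generate the same group modulo constants. On $T$, this group has rank at most $t$. Choose $t$ coordinates with independent directions. The corresponding functions $x_j-1$ generate a subgroup of finite index. Comparing divisors, for any coordinate $x_{j'}$ there is a chosen one $x_j$ with $(x_{j'}-1)/(x_j-1)$ constant, that is, $x_{j'}=x_j$ on $T$. In particular, coordinates with the same direction are equal.

Since $T\neq\G$, two coordinates $x_j$ and $x_{j'}$ are equal on $T$, and they belong to different factors. Then $L_j/L_{j'}$ is constant. The polar divisor of $L_j$ is the divisor of $u_2-1$ in the corresponding factor. So the coordinates $u_2$ of these two factors have the same direction, and they are equal. Two of our roots coincide, a contradiction.
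\end{proof}

\section{The trace form}\label{sec:trace}

We now place ourselves under the assumptions of Proposition \ref{prop:degree}. We may assume that $N:=[K(\xi):K]\leq D^r$. Let $\cO$ be the ring of integers of $K$. The \emph{size} of an element of $K$ is the largest modulus of its conjugates. Given an embedding of $K$, we write $\|H\|$ for the Euclidean norm of the coefficients of a Laurent polynomial $H$.

\subsection{A module of linear forms}

Let $\cR$ be the ring of Laurent polynomials over $\cO$ of degree $D^{o(1)}$ whose coefficients have moderate size. It is a domain, stable under the derivations $\theta_j:=x_j\,\partial/\partial x_j$. Let $\cF$ be its field of fractions and $\cC\subset\cF$ the subfield of constants. Let $\cD$ be the ring of differential operators in the $\theta_j$ with coefficients in $\cF$; their orders are independent of $D$. Let $\cD_j$ be the space of operators of order at most $j$.

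A $K$-linear form $\mu:K(x)\to K$ is \emph{null} if there are $g\in\cR\smallsetminus\{0\}$ and $c>0$ such that
\[\mu(gx^m)=0\quad\text{for }|m|\leq D^c.\]
Let $\cM$ be the space of forms modulo null forms. The rule $(\mu P)(H):=\mu(PH)$ makes $\cM$ a right $\cD$-module. Indeed, if $P\in\cD_j$ has common denominator $g_1$, then $P$ maps $(gg_1)^{j+1}x^m$ to $gx^m$ times a Laurent polynomial of degree $D^{o(1)}$. In particular, $\cM$ is a vector space over $\cF$.

A form on $K[x^{\pm1}]$ defines an element of $\cM$, by extending it arbitrarily. Complex conjugation is an automorphism of $K$ which commutes with every embedding. Set $H^\dagger(x):=\overline H(1/x)$, where the bar acts on the coefficients. We shall consider the three forms
\[\lambda(H):=\text{constant term of }H,\qquad \nu(H):=\Tr_{K(\xi)/K}H(\xi),\qquad \nu'(H):=\overline{\nu(H^\dagger)}.\]
Note that $\lambda\neq0$ and $\lambda\theta_j=0$ in $\cM$.

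Set
\[J:=\det\bigl(D\,\delta_{ij}-\theta_j\log L_i\bigr)\quad\text{and}\quad\Theta:=\Delta J,\]
where $\Delta:=\prod(x_j-1)$, multiplied by $\omega x_*-1$ in the mixed case. Clearing denominators column by column, we see that $\Theta\in\cO[x]$ and that $\Theta-D^r\Delta$ has coefficients of size $O(D^{r-1})$. Since $\det B=\pm1$,
\begin{equation}\label{eq:theta1}
\Theta(1,\ldots,1)=\pm(\omega-1)\text{ in the mixed case, and }\pm1\text{ otherwise}.
\end{equation}

Let $(\partial_i)$ and $(\partial'_i)$ be the bases of vector fields dual to the closed forms
\begin{equation}\label{eq:forms}
\dlog x_i-\tfrac1D\dlog L_i\quad\text{and}\quad\dlog x_i+\tfrac1D\dlog L_i^\dagger.
\end{equation}
The $\partial_i$ commute, as do the $\partial'_i$, and $(\partial_iH)^\dagger=-\partial'_i(H^\dagger)$. So $\dagger$ turns each linear relation among the $\nu\partial^\alpha$ into one among the $\nu'\partial'^\alpha$, and conversely. The fields $\Theta\partial_i$ and $\Theta^\dagger\partial'_i$ have coefficients in $\cO[x^{\pm1}]$, of bounded degree and of size $O(D^r)$.

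The function $L_iL_i^\dagger$ has order $2b_{ij}$ along $x_j=1$. Looking near $(1,\ldots,1)$, we see that the forms $\dlog(L_iL_i^\dagger)$ are linearly independent. Consequently,
\begin{equation}\label{eq:indep}
\text{the fields }\partial'_i-\partial_i\text{ are linearly independent over }\cF.
\end{equation}

A form $\mu$ is \emph{tame} if $\mu(x^m)$ belongs to $\cO$ and has size at most $D^C$ for $|m|\leq D^{1/3}$. By \eqref{eq:size}, $D\nu$ and $D\nu'$ have this property up to $|m|\leq D^{1/2}$. Hence, if $g_0=(\Theta\Theta^\dagger)^{2t}$ and $|\alpha|\leq t$, the forms $D\nu\partial^\alpha g_0$ and $D\nu'\partial'^\alpha g_0$ are tame. Here, $|\alpha|$ is the order of $\partial^\alpha$.

\subsection{Two lemmas on matrices}

We use two scales, $W:=D^c$ and $M:=\lfloor D^\eta\rfloor$. First $c$ is chosen small, and then $\eta$ is chosen much smaller. Set $p:=(2M+1)^r$. Among the Laurent polynomials of degree at most $M$, or at most $M/2$, the multiples of a given nonzero $g\in\cR$ form a subspace of codimension $o(p)$.

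Let $\mu_1,\ldots,\mu_s$ be tame forms, or tuples of tame forms of a common length. Their \emph{matrix} is that of the map
\[(y_1,\ldots,y_s)\mapsto\Bigl(\sum_i\mu_i(y_ix^m)\Bigr)_{|m|\leq W},\]
where the $y_i$ are Laurent polynomials of degree at most $M$.

\begin{lemma}\label{lem:rank}
If the $\mu_i$ span a space of dimension $h$ over $\cF$, their matrix has rank $(h+o(1))p$. It is injective if $h=s$.
\end{lemma}

\begin{proof}
Suppose $h=s$ and fix $c$. If the matrix has a kernel, Cramer's rule gives a nonzero kernel vector over $\cO$ of size at most $\exp(O(p\log D))$. If this happens for arbitrarily small $\eta$, the diagonal argument produces a relation over $\cR$, a contradiction.

In general, extract a basis from the $\mu_i$. For each other index $i$, there is $g\neq0$ in $\cR$ such that $\mu_ig$ is an $\cR$-linear combination of the basis, on all monomials of degree at most some $D^{c_1}$. Take $c<c_1$. Then, apart from a subspace of codimension $o(p)$, the $i$-th block of columns adds nothing to the image.
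\end{proof}

\begin{lemma}\label{lem:product}
Let $\sA=(\sA_1\,|\,\sA_2)$ be a matrix over $\cO$ with at most $D$ rows and columns, and with entries of size at most $D^C$. Suppose $\sA_2$ has $p_2$ columns and $\rank\sA\geq\rank\sA_1+p_2-p_0$. Let $\varepsilon<1$. Assume that, for at least a quarter of the embeddings of $K$, there is a subspace of $\C^{p_2}$ of dimension $p_1$ on which ${\rm dist}(\sA_2y,{\rm Im}\,\sA_1)\leq\varepsilon\|y\|$. Then
\[(p_1-p_0)\log(1/\varepsilon)\leq4(C+1)(\rank\sA_1+p_2)\log D.\]
\end{lemma}

\begin{proof}
Choose a basis of the columns of $\sA_1$, and complete it with columns of $\sA_2$ to a basis of the columns of $\sA$. At most $p_0$ columns of $\sA_2$ are left out. Some maximal minor of the chosen columns is a nonzero element of $\cO$. In each embedding, it is bounded by the volume they span, which is at most $D^{(C+1)\rank\sA}$. In the embeddings of the statement, project orthogonally to ${\rm Im}\,\sA_1$. At least $p_1-p_0$ singular values of the projected columns are at most $\varepsilon$, so the bound improves by a factor $\varepsilon^{p_1-p_0}$. The product over all embeddings is at least $1$.
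\end{proof}

\subsection{Behavior near the unit torus}\label{sec:local}

An embedding of $K$ is \emph{good} if $|1-\omega|\geq1/2$ in it. Since $1-\omega$ is a nonzero algebraic integer of size at most $2$, at least half of the embeddings are good. Fix a good embedding; all estimates will be uniform in this choice.

Write $x={\rm e}^{is}$ with $s\in(\C/2\pi\Z)^r$. Let $X$ be the set of points $s$ corresponding to the conjugates of $\xi$ over $K$. They satisfy ${\rm Im}\,s=O(\log D/D)$, and
\[\nu(H)=\sum_{s\in X}H(s),\qquad\nu'(H)=\sum_{s\in X}H(\bar s).\]

On the polydisk $|s_j|<1/4$, both $\log L_i$ and $\log L_i^\dagger$ are the sum of $\sum_jb_{ij}\log s_j$ and a bounded holomorphic function. Let $U$ be the polydisk of radius $1/100$ centered at $s_0:=(1/10,\ldots,1/10)$. Near $\overline U$, choose branches with $\log L^\dagger(\bar s)=\overline{\log L(s)}$, and set
\[\tau:=s+\frac iD\log L,\qquad\tau':=s-\frac iD\log L^\dagger,\qquad\psi:=\tau'^{-1}\circ\tau.\]
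These maps are ${\rm id}+O(1/D)$. The forms \eqref{eq:forms} are $i\,{\rm d}\tau$ and $i\,{\rm d}\tau'$. If $s\in X\cap U$, then ${\rm e}^{iD\tau(s)}=1$ by \eqref{eq:system}. So $\tau(s)$ is real and $\tau'(\bar s)=\tau(s)$. Therefore $\psi(s)=\bar s$, and for every holomorphic function $F$,
\begin{equation}\label{eq:mirror}
(\partial'^\alpha F)(\bar s)=\partial^\alpha(F\circ\psi)(s)\qquad(s\in X\cap U).
\end{equation}
Note also that $|\Theta|$ and $|\Theta^\dagger|$ are comparable to $D^r$ on $U$.

Fix a small $\rho>0$, and let $Q_i$ be the real cube centered at $s_0$ with half side $i\rho$.

\begin{lemma}\label{lem:cutoff}
There are a Laurent polynomial $\chi$ of degree at most $M/4$ and, for each holomorphic $f:U\to\C$ with $\|f\|_U:=\sup|f|<\infty$, a Laurent polynomial $[f]$ of degree at most $M/8$, such that for $|{\rm Im}\,s|\leq D^{-2/3}$:
\begin{itemize}
\item $|\chi|\leq2$, and $\chi\geq1/2$ on $Q_1$;
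\item if ${\rm Re}\,s\in Q_4$, then $|[f]-f|\leq{\rm e}^{-c_0M}\|f\|_U$;
\item $|[f]|\leq\Gamma\|f\|_U$, and if ${\rm Re}\,s\notin Q_2$, then $\Gamma|\chi|\leq{\rm e}^{-c_0M}$.
\end{itemize}
Here, $\Gamma\geq1$ is independent of $f$, and $c_0>0$ is a constant.
\end{lemma}

\begin{proof}
Let $\chi$ be the convolution of the indicator of $Q_{3/2}$ with the kernel $\prod_j\cos^{2\lfloor M/4\rfloor}(s_j/2)$, normalized to have mass $1$. Since $|\cos(z/2)|^2=\cos^2({\rm Re}\,z/2)+\sinh^2({\rm Im}\,z/2)$, the first item holds, and $|\chi|\leq{\rm e}^{-c_1M}$ when ${\rm Re}\,s\notin Q_2$. Let $[f]$ be the Taylor polynomial of $f$ at ${\rm e}^{is_0}$, in the variables $x_j$, of degree $\lfloor\epsilon M\rfloor$ in each. It converges geometrically near $Q_4$ if $\rho$ is small, and we may take $\Gamma={\rm e}^{C\epsilon M}$. It remains to choose $\epsilon$ small.
\end{proof}

A point $s\in X$ is \emph{inner} if ${\rm Re}\,s\in Q_3$, and \emph{outer} otherwise. An estimate holds \emph{near} $s$ if it holds on a polydisk around $s$ of radius comparable to $D^{-3/4}$. By Cauchy's inequalities, it may then be differentiated a bounded number of times, at $s$ or $\bar s$, at the cost of a factor $D^C$.

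We shall also need three elementary facts.
\begin{enumerate}
\item[(a)] If $v$ is holomorphic on $U$, and if $\|v\|_U$ and $1/\sup_{Q_1}|v|$ are moderate, then $1/v$ is moderate on a polydisk of radius $1/D^{o(1)}$ centered in $Q_1$. To see this, apply Markov's inequality on $Q_1$ to a Taylor polynomial of $v$ of degree $D^{o(1)}$.
\item[(b)] If $g\neq0$ is a Laurent polynomial of degree $D^{o(1)}$ and $Q\subset U$ is a real cube of side $1/D^{o(1)}$, then $\|g\|/\sup_Q|g|$ is moderate. This follows from Lagrange interpolation.
\item[(c)] If $E$ is a subset of the real torus of normalized measure $b$, there is a space of Laurent polynomials $y$ of degree at most $M/2$, of dimension at least $4^{-r-1}bp$, on which $\int_E|y|^2\geq b\|y\|^2/2$. Indeed, the eigenvalues of the Hermitian form $\int_E|y|^2$ lie in $[0,1]$ and have mean $b$.
\end{enumerate}

\section{Rigidity of the trace form}\label{sec:rigid}

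The goal of this section is the following result.

\begin{proposition}\label{prop:rigid}
There is $\delta\in\cC$ such that $\nu=\lambda\,\delta J$ in $\cM$.
\end{proposition}

\subsection{The equations have constant coefficients}

\begin{lemma}\label{lem:constant}
The linear relations over $\cF$ among the $\nu\partial^\alpha$ are spanned by relations with coefficients in $\cC$.
\end{lemma}

\begin{proof}
It is enough to treat a relation with minimal support $S$, where $S$ has at least two elements. Let $t$ be the largest order in $S$. Set $g_0:=(\Theta\Theta^\dagger)^{2t}$, $\mu_\alpha:=D\nu\partial^\alpha g_0$ and $\mu'_\alpha:=D\nu'\partial'^\alpha g_0$. The relation and its image under $\dagger$ may be written
\begin{equation}\label{eq:rel}
\sum_{\alpha\in S}\mu_\alpha(g_\alpha H)=0\quad\text{and}\quad\sum_{\alpha\in S}\mu'_\alpha(g'_\alpha H)=0\qquad(\deg H\leq D^{c_1}),
\end{equation}
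with $g_\alpha\in\cR\smallsetminus\{0\}$ and $g'_\alpha:=(-1)^{|\alpha|}g_\alpha^\dagger$. Fix $\beta\in S$. The $\mu'_\alpha$ with $\alpha\neq\beta$ are linearly independent. We must prove that $g_\alpha/g_\beta$ is constant. Choose $c<c_1$ and $\eta$ as in Lemma \ref{lem:rank}.

\medskip
\noindent{\bf Step 1: transport of the first relation.}
In a good embedding, the functions $w_\alpha:=\bigl((g_0g_\alpha)\circ\psi^{-1}\bigr)/g_0$ are holomorphic and moderate on $U$. We claim that for some $c_2>0$,
\begin{equation}\label{eq:transport}
\Bigl|\sum_\alpha\mu'_\alpha\bigl([w_\alpha]\chi H\bigr)\Bigr|\leq{\rm e}^{-c_2M}\|H\|\qquad(\deg H\leq2W).
\end{equation}
Set $F:=\chi H$ and
\[\widehat F:=\sum_{|\gamma|<M}\bigl[(\psi-{\rm id})^\gamma\bigr]\frac{1}{\gamma!}\frac{\partial^\gamma F}{\partial s^\gamma}.\]
Recall that $\psi-{\rm id}=O(1/D)$, whereas each derivative costs $O(D^{3/4})$ in Cauchy's inequalities. So Lemma \ref{lem:cutoff} and Taylor's formula show that $\widehat F-F\circ\psi$ is exponentially small in $M$, relative to $\|H\|$, near inner points. Likewise, $\widehat F$ and $[w_\alpha]F$ are exponentially small near outer points. The operators $\partial^\alpha g_0$ and $\partial'^\alpha g_0$ have Laurent polynomial coefficients of size $D^C$. Thus, up to exponentially small errors, \eqref{eq:mirror} gives
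\[\mu_\alpha(g_\alpha\widehat F)\approx D\sum_{s\text{ inner}}\partial^\alpha\bigl(g_0g_\alpha\cdot F\circ\psi\bigr)(s)=D\sum_{s\text{ inner}}\partial'^\alpha(g_0w_\alpha F)(\bar s)\approx\mu'_\alpha([w_\alpha]F).\]
The left sides add up to $0$ by \eqref{eq:rel}. This proves \eqref{eq:transport}.

\medskip
\noindent{\bf Step 2: comparison with the second relation.}
Set
\[v_\alpha:=w_\alpha g'_\beta-w_\beta g'_\alpha\quad\text{and}\quad\widehat v_\alpha:=[w_\alpha]g'_\beta-[w_\beta]g'_\alpha.\]
Let $y$ have degree at most $M/2$ and let $|m|\leq W$. Apply \eqref{eq:transport} to $g'_\beta yx^m$, and subtract the second relation \eqref{eq:rel} applied to $[w_\beta]\chi yx^m$. We find that the matrix of $(\mu'_\alpha)_{\alpha\neq\beta}$, which is injective, maps $(\widehat v_\alpha\chi y)_\alpha$ to a vector of norm at most ${\rm e}^{-c_2M/2}\|y\|$.

Suppose that in at least half of the good embeddings, some $1/\sup_{Q_1}|v_\alpha|$ has a common moderate bound. By (a) and (c), each of these embeddings has a space of $y$, of dimension $p/D^{o(1)}$, on which $\|y\|/\|\widehat v_\alpha\chi y\|$ is moderate. Lemma \ref{lem:product}, with $\sA_1$ empty, gives $pM/D^{o(1)}=O(p\log D)$. This is false, since $M=\lfloor D^\eta\rfloor$.

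Hence, in at least a quarter of all embeddings, the functions
\[\Phi_\alpha:=(g_\alpha\circ\psi^{-1})\,g'_\beta-(g_\beta\circ\psi^{-1})\,g'_\alpha\]
are uniformly negligible on $Q_1$.

\medskip
\noindent{\bf Step 3: monodromy.}
The function $\Phi_\alpha$ continues analytically to the Riemann domain $1/20<|s_j|<1/5$, $|\arg s_j|<3\pi$, and it is moderate there. By the two-constants theorem, it is negligible on every fixed compact subset. Let $b^j$ be the $j$-th column of $B$. After one turn around $s_j=0$, the map $\tau$ has decreased by $2\pi b^j/D$ and $\tau'$ has increased by the same amount. So $\psi^{-1}$ is replaced by $\phi_j\circ\psi^{-1}$, where
\[\phi_j:=\tau^{-1}\circ\bigl(\tau+4\pi b^j/D\bigr).\]

Consider a nonzero coefficient of $g_\beta g'_\beta$. By the product formula, its inverse is uniformly moderate outside at most an eighth of the embeddings, which we discard. By (b) and (a), there is a polydisk of radius $1/D^{o(1)}$, centered in $Q_1$, on which $1/g_\beta$ and $1/g'_\beta$ are moderate. Set $f:=g_\alpha/g_\beta$. Comparing the two branches of $\Phi_\alpha$, we see that $f\circ\phi_j-f$ is negligible on a concentric polydisk of comparable radius.

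For $s$ in a slightly smaller polydisk, the function
\[z\mapsto f\circ\tau^{-1}\bigl(\tau(s)+4\pi zb^j/D\bigr)-f(s)\]
is holomorphic and moderate for $|z|\leq D^{1/2}$. It is negligible at the integers $0\leq z\leq D^{1/4}$. Interpolate at $0,1,\ldots,l$, where $l$ is a small power of $D$. This bounds its derivative at $0$ by $2^{O(l)}$ times a negligible quantity, plus $(Cl/D^{1/2})^l$ times a moderate one. So this derivative is negligible.

The $b^j$ form a basis. Thus the polynomials $g_\beta\theta_ig_\alpha-g_\alpha\theta_ig_\beta\in\cR$ are negligible on that polydisk. By (b), their coefficients are negligible in at least an eighth of the embeddings. They are moderate in all embeddings, so they vanish by the product formula. Hence $f$ is constant.
\end{proof}

Set $\cN:=\nu\cD$ and $\cN':=\nu'\cD$. By Lemma \ref{lem:constant}, $\nu P=0$ implies $\nu\partial_iP=0$. So we may define commuting endomorphisms of the $\cD$-module $\cN$ by
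\[e_i(\nu P):=\nu\partial_iP.\]
Similarly, set $e'_i(\nu'P):=\nu'\partial'_iP$. Let
\[h(j):=\dim_\cF\nu\cD_j=\dim_\cF\nu'\cD_j.\]
This is a Hilbert function, so it is a polynomial for large $j$. Proposition \ref{prop:rigid} is trivial if $\nu=0$, so we assume $h(j)\geq1$. For $t\geq1$, consider the submodule
\[\cU_t:=\bigl\{\mu\in\cN\cap\cN'~;~e^\beta\mu=e'^\beta\mu\text{ for }|\beta|\leq t\bigr\}.\]

\subsection{The two modules nearly coincide}

\begin{lemma}\label{lem:coincide}
For each $t$, the codimension $u(j)$ of $\cU_t\cap\nu'\cD_j$ in $\nu'\cD_j$ satisfies $u(j)/h(j)\to0$ as $j\to\infty$.
\end{lemma}

\begin{proof}
Consider the tuples $\bnu:=(\nu\partial^\beta)_{|\beta|\leq t}$ and $\bnu':=(\nu'\partial'^\beta)_{|\beta|\leq t}$. Projection to the first component identifies $\bnu\cD_j$ with $\nu\cD_j$, $\bnu'\cD_j$ with $\nu'\cD_j$, and $\bnu\cD\cap\bnu'\cD$ with $\cU_t$. Set $g_0:=(\Theta\Theta^\dagger)^{2t}$, $\bmu:=D\bnu g_0$ and $\bmu':=D\bnu'g_0$.

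Fix integers $j$ and $l$. Below, $C$ depends on $t$ but not on $j$ or $l$. Let $\sA_1$ be the matrix of the $\bmu\theta^\gamma$ with $|\gamma|\leq j+l$. Let $\sA_2$ be the matrix of $u(j)$ elements $\bmu'\theta^\alpha$, $|\alpha|\leq j$, which are linearly independent modulo $\bnu\cD$. Choose $c$ so small that $(3W)^{j+l}\leq D$. Then all entries have size at most $D^C$. By Lemma \ref{lem:rank},
\[\rank\sA_1=\bigl(h(j+l)+o(1)\bigr)p\quad\text{and}\quad\rank(\sA_1\,|\,\sA_2)=\rank\sA_1+u(j)p-o(p).\]

Fix a good embedding. Expand $(\theta^\alpha H)\circ\psi$ by Taylor's formula to order $l$, and move the coefficients to the right of the derivations. This gives bounded holomorphic functions $f_{\alpha\gamma}$ on $U$ such that, near inner points and for $\deg H\leq2W$,
\[\Bigl|(g_0\theta^\alpha H)\circ\psi-g_0\sum_{|\gamma|\leq j+l}\theta^\gamma(f_{\alpha\gamma}H)\Bigr|\leq D^{C-l/2}\|H\|.\]
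Take $H=\chi yx^m$ with $\deg y\leq M/2$ and $|m|\leq W$. Apply $\partial^\beta$, use \eqref{eq:mirror}, and sum over the inner points. By Lemma \ref{lem:cutoff}, replacing $f_{\alpha\gamma}$ with $[f_{\alpha\gamma}]$ and restoring the outer points causes exponentially small errors. Therefore
\[\Bigl\|(\bmu'\theta^\alpha)(\chi yx^m)-\sum_\gamma(\bmu\theta^\gamma)\bigl([f_{\alpha\gamma}]\chi yx^m\bigr)\Bigr\|\leq D^{C-l/2}\|y\|.\]

By (c) with $E=Q_1$, the norm $\|\chi y\|$ is comparable to $\|y\|$ on a space of dimension at least $bp$, where $b>0$ is independent of $j$ and $l$. So ${\rm dist}(\sA_2y,{\rm Im}\,\sA_1)\leq D^{C-l/2}\|y\|$ on a space of dimension at least $bu(j)p$. Lemma \ref{lem:product} yields
\[b\,u(j)\,(l/2-C)\leq C\bigl(h(j+l)+u(j)\bigr).\]
Hence $u(j)\leq Ch(j+l)/l$ for large $l$. Since $h(j+l)/h(j)\to1$ as $j\to\infty$ and $l$ is arbitrary, the lemma follows.
\end{proof}

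\begin{lemma}\label{lem:finite}
The space $\cN$ has finite dimension over $\cF$. Moreover, $\cN'=\cN$ and $e'_i=e_i$.
\end{lemma}

\begin{proof}
Let $\deg$ and $\deg'$ be the degree functions of the filtrations $(\nu\cD_j)$ and $(\nu'\cD_j)$. The ring ${\rm gr}\,\cD$ is a polynomial ring over $\cF$. So both filtrations induce good filtrations on $\cN\cap\cN'$, and two good filtrations differ by a bounded shift \cite[Appendix D]{HTT}. Thus $|\deg-\deg'|\leq t_0$ on nonzero elements of $\cN\cap\cN'$, for some $t_0$. Fix $t>2t_0$.

Set $T_i\mu:=e_i\mu-\mu\partial_i$ on $\cN$ and $T'_i\mu:=e'_i\mu-\mu\partial_i$ on $\cN'$. Then
\[T_i(\nu P)=\nu(\partial_iP-P\partial_i)\quad\text{and}\quad T'_i(\nu'P)=\nu'(\partial'_iP-P\partial_i).\]
So $T_i$ does not increase $\deg$, whereas $T'_i$ acts on ${\rm gr}\,\cN'$ as multiplication by the symbol of $\partial'_i-\partial_i$. If $\mu\in\cU_t$, the binomial formula gives $T_i^t\mu=(T'_i)^t\mu$. Hence
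\[\deg'\bigl((T'_i)^t\mu\bigr)\leq\deg\mu+t_0<\deg'\mu+t.\]
Thus the $t$-th powers of these symbols annihilate ${\rm gr}\,\cU_t\subset{\rm gr}\,\cN'$. By \eqref{eq:indep}, the symbols span all linear forms. The finitely generated module ${\rm gr}\,\cU_t$ therefore has finite dimension.

By Lemma \ref{lem:coincide}, $h$ is bounded, and then $u(j)=0$ for large $j$. So $\cU_t=\cN'$. Since $\dim\cN=\dim\cN'$, we are done.
\end{proof}

\subsection{The eigenvalues}

\begin{lemma}\label{lem:closed}
We have $\nu\partial_i=0$ in $\cM$ for all $i$.
\end{lemma}

\begin{proof}
Let $\mathbb A:=\cC[e_1,\ldots,e_r]$. By Lemma \ref{lem:constant}, $\cN$ is a free module over $\mathbb A\otimes_\cC\cF$ with generator $\nu$. For $\gamma\in\mathbb A\otimes\cF$, we have $(\nu\gamma)\partial_i=\nu(e_i\gamma-\partial_i(\gamma))$. Write $\nu'=\nu\gamma J^\dagger/J$. By Lemma \ref{lem:finite}, $\nu'$ is also a generator, so $\gamma$ is invertible.

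Write $\partial'_i=\sum_lc_{il}\partial_l$. Each of our two bases of fields preserves the volume form defined by its dual basis, and the ratio of these volume forms is $J^\dagger/J$. So $\sum_l\partial_l(c_{il}J^\dagger/J)=0$. The identity $\nu'\partial'_i=e_i\nu'$ becomes $\partial'_i(\gamma)=\gamma\bigl(\sum_lc_{il}e_l-e_i\bigr)$, that is,
\[{\rm d}\gamma=-\frac\gamma D\sum_le_l\,\dlog(L_lL_l^\dagger).\]
For each $D$, this is an identity between commuting matrices of rational functions. Since $\gamma$ is invertible and single valued around $x_j=1$, the matrix $\frac2D\sum_lb_{lj}e_l$ is diagonalizable with integer eigenvalues. As $B$ is unimodular, each $e_i$ is diagonalizable with eigenvalues in $\frac D2\Z$. Consequently,
\[\nu\partial_i=\nu\partial_i\,\pi(\partial_i),\]
where $\pi(z):=1-\prod(1-z/\kappa)$, the product being over the nonzero eigenvalues $\kappa$ of $e_i$. The polynomial $\pi$ has bounded degree and rational coefficients of size $O(1/D)$.

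Suppose the tame form $\mu:=D\nu\partial_i\Theta^2$ is not null. Then its matrix $\sA$ is injective. Set $\widehat\Theta:=D^{-r}\Theta$. Given $l$, there is $l'$ such that $P:=\partial_i\pi(\partial_i)^l\widehat\Theta^{l'+2}$ has Laurent polynomial coefficients of bounded degree and of size $O(D^{-l})$. We have $\mu\widehat\Theta^{l'}=D^{2r+1}\nu P$ in $\cM$. So, if $c$ is small, there is $g\neq0$ in $\cR$ such that
\[\bigl\|\sA(\widehat\Theta^{l'}y)\bigr\|\leq D^{C-l/2}\|y\|\]
for all multiples $y$ of $g$ of degree at most $M/2$, with $C$ independent of $l$. In a good embedding, $|\widehat\Theta|$ is bounded below on $Q_1$. By (c), $\|\widehat\Theta^{l'}y\|$ is comparable to $\|y\|$ on a space of such $y$ of dimension at least $bp$, with $b>0$ independent of $l$. For large $l$, this contradicts Lemma \ref{lem:product}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rigid}}

Set $\nu_1:=\nu J^{-1}$. The field $\theta_j$ preserves the invariant volume form of $\G$. So, if $\theta_j=\sum c_l\partial_l$, then $J^{-1}\theta_j=\sum\partial_l\circ(c_l/J)$. By Lemma \ref{lem:closed}, $\nu_1\theta_j=0$ in $\cM$. Choose $g\neq0$ in $\cR$ and a small $c>0$ such that $\nu_1(\theta_j(gH))=0$ for all $j$ and all $H$ of degree at most $3D^c$.

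Let $y$ be a multiple of $g^l$ of degree at most $M/2$, and let $|m|\leq D^c$. Using the last identity $l$ times,
\[m_j^l\,\nu_1\bigl(\widehat\Theta^{l+1}yx^m\bigr)=(-1)^l\,\nu_1\bigl(\theta_j^l(\widehat\Theta^{l+1}y)\,x^m\bigr).\]
The polynomial $\theta_j^l(\widehat\Theta^{l+1}y)$ is $\widehat\Theta$ times a polynomial of norm $O(M^l)\|y\|$. So the tame form $\mu:=D\nu\Delta=D\nu_1\Theta$ satisfies
\[\bigl|\mu(\widehat\Theta^lyx^m)\bigr|\leq D^C(M/|m|)^l\|y\|\qquad(0<|m|\leq D^c),\]
with $C$ independent of $l$.

Keep only the rows $D^{2\eta}\leq|m|\leq D^c$ in the matrix of $\mu$. Take $l$ large in terms of $\eta$. As in the proof of Lemma \ref{lem:closed}, (c) and Lemma \ref{lem:product} show that this truncated matrix is not injective. This holds for every small $\eta$, with $c$ fixed. By Cramer's rule and the diagonal argument, there is $y\neq0$ in $\cR$ such that, for $|m|\leq D^c$, the number $\mu(yx^m)$ vanishes unless $|m|$ is below a bound $D^{o(1)}$.

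In other words, $\mu y=\lambda y_1$ in $\cM$, where $y_1:=\sum_{|m|\leq D^c}\mu(yx^{-m})x^m\in\cR$. So $\nu_1=\lambda\delta$ for some $\delta\in\cF$. Finally, $0=\nu_1\theta_j=-\lambda\,\theta_j(\delta)$ and $\lambda\neq0$. Hence $\delta$ is constant.\qed

\section{Irreducibility}\label{sec:irred}

\subsection{Proof of Proposition \ref{prop:degree}}\label{sec:degree}

By Proposition \ref{prop:rigid}, there are $g\neq0$ in $\cR$, $c>0$ and $\delta\in K$ such that
\begin{equation}\label{eq:final}
\nu(\Delta y)=\delta\,\lambda(\Theta y)\quad\text{for all multiples }y\text{ of }g\text{ of degree at most }D^c.
\end{equation}
If $\delta$ were $0$, the coefficients of $\Delta g$ would give a kernel vector of the matrix in Lemma \ref{lem:traces}. Since $\xi$ is generic, $\delta\neq0$. The proposition now follows from the next two lemmas.

\begin{lemma}
In every embedding, $|\delta|\,D^r\leq(1+o(1))N$.
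\end{lemma}

\begin{proof}
Let $V$ be the space of multiples of $\Delta g$ of degree at most $M$. It has dimension $(1-o(1))p$. Division by $x_j-\zeta$ with $|\zeta|=1$ multiplies norms by at most $2M+1$. So for $y\in V$ of norm $1$, and $\eta$ small,
\[\|Jy-D^ry\|=O(D^{r-1}M^{r+1})=o(D^r).\]
By \eqref{eq:final}, $\nu(yy^\dagger)=\delta\,\lambda(Jyy^\dagger)=\delta D^r(1+o(1))$. Sum this over an orthonormal basis of $V$. At each conjugate $x$ of $\xi$, the inequalities of Cauchy--Schwarz and Bessel, together with \eqref{eq:size}, give $\sum_y|y(x)y^\dagger(x)|\leq(1+o(1))p$. Hence $|\delta|D^r\dim V\leq(1+o(1))Np$.
\end{proof}

\begin{lemma}
In some embedding, $|\delta|\geq1/\sqrt3-o(1)$. If the system is not mixed, then $|\delta|\geq1-o(1)$ in some embedding.
\end{lemma}

\begin{proof}
Extend each finite valuation $v$ to Laurent polynomials, as the least valuation of a coefficient. This extension is multiplicative by Gauss's lemma. Take $y=gx^m$ in \eqref{eq:final}, with $-m$ running over the exponents of $\Theta g$. By \eqref{eq:size},
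\[v(\delta)+v(\Theta)\geq-\epsilon\,v(D),\qquad\text{where }\epsilon=D^{-1+o(1)}.\]
Note that $\epsilon\log D\to0$ and $v(\Theta)\leq v(\Theta(1,\ldots,1))$. By the product formula, the mean of $\log|\delta|$ over the embeddings is at least minus the mean of $\log|\Theta(1,\ldots,1)|$, up to $o(1)$.

By \eqref{eq:theta1}, this settles the unmixed case. It also settles the case where $\omega$ has order $d\geq3$. Indeed, the geometric mean of $|1-\omega|$ is then $1$ unless $d$ is a power of a prime $q$, in which case it is $q^{1/\varphi(d)}\leq\sqrt3$.

There remains the mixed case with $\omega=-1$. Then $\Theta\in\Z[x]$ has content $1$ or $2$. If the content is $1$, we conclude as in the unmixed case. Otherwise, write $\Theta=2\Theta_1$ and $\delta_1:=2\delta$, so that $\Theta_1(1,\ldots,1)=\pm1$. Let $v$ be a valuation with $v(2)=1$; we know that $v(\delta_1)\geq-o(1)$. We improve this using the Frobenius congruence and the Cartier operator.

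Write $\Delta\Theta_1=\sum c_mx^m$ and set $F:=\sum c_{2m}x^m$. Since $x_*^2-1$ divides $\Delta$, the polynomial $x_*-1$ divides $F$. Scale $g$ so that $v(g)=0$, and let $y=gx^m$ with $|m|=D^{o(1)}$. Modulo elements of valuation at least $1-o(1)$,
\[\delta_1^2\,\lambda(\Theta_1y)^2=\nu(\Delta y)^2\equiv\nu(\Delta^2y^2)=\delta_1\,\lambda(\Delta\Theta_1y^2)\equiv\delta_1\,\lambda(Fy)^2.\]
Thus $\lambda\bigl((\delta_1\Theta_1-\sqrt{\delta_1}\,F)\,y\bigr)$ has valuation at least $1/2-o(1)$. By Gauss's lemma, so does $\delta_1\Theta_1-\sqrt{\delta_1}\,F$. Evaluating at $(1,\ldots,1)$ gives $v(\delta_1)\geq1/2-o(1)$. The product formula now shows that $|\delta|\geq1/\sqrt2-o(1)$ in some embedding.
\end{proof}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{theo:mis}]
Fix $k$ and $n$ with $r\geq1$. Suppose that, for infinitely many $D$, there is $\omega$ such that the corresponding parameters are not all conjugate over $\Qab$. They then split into at least two orbits over some abelian number field $K$ containing $\omega$. Choose $a$ in a smallest orbit. By \S\ref{sec:system},
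\[[K(\xi):K]=[K(a):K]\leq\bigl(1/2+o(1)\bigr)D^r.\]
On the other hand, Lemmas \ref{lem:size} and \ref{lem:generic} allow us to apply Proposition \ref{prop:degree}. Since $1/\sqrt3>1/2$, we have a contradiction.

So for large $D$, the roots of $R_{k,n,d}$ with a given $\omega$ are conjugate over $\Qab$. The primitive $d$-th roots of unity are conjugate over $\Q$. Hence all the roots of $R_{k,n,d}$ are conjugate over $\Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:gleason}]
Fix $n\geq4$ and $q\geq1$. There are at most $(1+o(1))D^{q(n-2)}$ tuples of $q$ distinct roots of $R_n$. Suppose that, for infinitely many $D$, they form at least two Galois orbits. Choose a tuple in a smallest orbit. By Lemmas \ref{lem:size} and \ref{lem:generic}, it defines a generic solution of an unmixed system in $q(n-2)$ variables, satisfying \eqref{eq:size}. By Proposition \ref{prop:degree} with $K=\Q$, its orbit has at least $(1-o(1))D^{q(n-2)}$ elements. This is a contradiction.

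So the Galois group of $R_n$ is $q$-transitive for large $D$. The case $q=1$ gives irreducibility. The case $q=6$ gives the second assertion, since a $6$-transitive finite permutation group is alternating or symmetric \cite{cameron}.
\end{proof}

\begin{thebibliography}{BEK}

\bibitem[AD]{AD} F. Amoroso and S. David, \emph{Le probl\`eme de Lehmer en dimension sup\'erieure}, J. Reine Angew. Math. 513 (1999), 145--179.

\bibitem[AZ]{AZ} F. Amoroso and U. Zannier, \emph{A relative Dobrowolski lower bound over abelian extensions}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 29 (2000), 711--727.

\bibitem[BG]{BG} R. L. Benedetto and V. Goksel, \emph{Misiurewicz polynomials and dynamical units, Part I}, arXiv:2201.07868.

\bibitem[Bi]{bilu} Yu. Bilu, \emph{Limit distribution of small points on algebraic tori}, Duke Math. J. 89 (1997), 465--476.

\bibitem[Bu]{buff} X. Buff, \emph{On postcritically finite unicritical polynomials}, New York J. Math. 24 (2018), 1111--1122.

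\bibitem[BEK]{BEK} X. Buff, A. L. Epstein and S. Koch, \emph{Rational maps with a preperiodic critical point}, arXiv:1806.11221.

\bibitem[C]{cameron} P. J. Cameron, \emph{Finite permutation groups and finite simple groups}, Bull. London Math. Soc. 13 (1981), 1--22.

\bibitem[G1]{goksel} V. Goksel, \emph{On the orbit of a post-critically finite polynomial of the form $x^d+c$}, Funct. Approx. Comment. Math. 62 (2020), 95--104.

\bibitem[G2]{goksel2} V. Goksel, \emph{A note on Misiurewicz polynomials}, J. Th\'eor. Nombres Bordeaux 32 (2020), 373--385.

\bibitem[HTT]{HTT} R. Hotta, K. Takeuchi and T. Tanisaki, \emph{$D$-modules, perverse sheaves, and representation theory}, Progr. Math. 236, Birkh\"auser, 2008.

\bibitem[L]{ljunggren} W. Ljunggren, \emph{On the irreducibility of certain trinomials and quadrinomials}, Math. Scand. 8 (1960), 65--70.

\bibitem[M]{milnor} J. Milnor, \emph{Arithmetic of unicritical polynomial maps}, in Frontiers in complex dynamics, Princeton Univ. Press, 2014, 15--24.

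\bibitem[Sa]{sano} K. Sano, \emph{Postcritically finite unicritical polynomials over CM fields}, arXiv:2611.16354.

\bibitem[Sc]{schinzel} A. Schinzel, \emph{Reducibility of lacunary polynomials I}, Acta Arith. 16 (1969/70), 123--159.

\bibitem[Se]{selmer} E. S. Selmer, \emph{On the irreducibility of certain trinomials}, Math. Scand. 4 (1956), 287--302.

\bibitem[Sm]{smyth} C. J. Smyth, \emph{On the product of the conjugates outside the unit circle of an algebraic integer}, Bull. London Math. Soc. 3 (1971), 169--175.

\end{thebibliography}

\end{document}
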